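# Rigidity of Irreducible Hermitian Symmetric Spaces of the Compact Type under Singular Degeneration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hwang and Mok proved that an irreducible Hermitian symmetric space $S$ of the compact type is preserved in smooth families with Kähler central fiber. We remove the hypothesis that the family be smooth. A reduced flat projective limit of $S$ is isomorphic to $S$ as soon as it has the integral cohomology ring of $S$. The same holds for all rational homogeneous spaces of Picard number one of types $A$, $D$, $E$. When such a space of type $A$, $D$ or $E$ has connected automorphism group, it has no nontrivial normal polarized degeneration with local complete intersection singularities.

A degeneration defines a non-archimedean metric on the ample generator of the Picard group. We show that this metric is that of a trivial family if its restrictions to certain linear subspaces and quadrics are. Linear subspaces cannot degenerate, and the degeneration of a quadric is visible in homology.

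---

Let $S$ be an irreducible Hermitian symmetric space of the compact type. Hwang and Mok [HM1] proved that a smooth Kähler limit of copies of $S$ is biholomorphic to $S$. Their later work [HM2, HM3] covers rational homogeneous spaces of Picard number one, apart from the exception $B_3/P_2$ found by Pasquier–Perrin [PP]. Gutt [G] obtained a version in large characteristic. All these results assume a smooth central fiber. Some hypothesis is needed, since $S$ degenerates to the cone over a hyperplane section. We show that a condition on cohomology is enough.

Call $S$ *admissible* if it is an irreducible Hermitian symmetric space of the compact type, or if $S=G/P$ has Picard number one and $G$ is simple and simply-laced. In the second case we call $S$ simply-laced. The remaining admissible spaces are the odd-dimensional quadrics and the Lagrangian Grassmannians.

**Theorem 1.** *Let $S$ be admissible. Let $\pi:X\to\Delta$ be a flat projective morphism onto the unit disk with $X_t\cong S$ for $t\ne0$. Suppose that $X_0$ is reduced and that $H^*(X_0,\mathbb Z)$ is isomorphic to $H^*(S,\mathbb Z)$ as a graded ring. Then $X_0\cong S$.*

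In the theorem of [HM1] the family is projective and topologically trivial, so Theorem 1 contains it. Integral coefficients cannot be replaced by rational ones (cf. (4.4)).

Theorem 1 follows from a criterion which assumes nothing on the singularities of $X_0$. By a *polarized degeneration* of $S$ we mean a flat projective morphism $\pi:X\to\Delta$ with $X$ normal, together with a $\pi$-ample line bundle $L$ such that $(X_t,L)\cong(S,\mathcal O(1))$ for $t\ne0$. Here $\mathcal O(1)$ is the ample generator of the Picard group, and $X_0$ may be reducible or non-reduced. Certain subdiagrams of the Dynkin diagram define quadrics in $S$, which we call *Levi quadrics* (cf. (1.3)). A Levi quadric of dimension $2m$ has two *rulings* by linear subspaces of dimension $m$, and these have different classes in $H_{2m}(S,\mathbb Q)$.

**Theorem 2.** *Let $(X,L)$ be a polarized degeneration of an admissible space $S$ with $X_0\not\cong S$.*

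*(a) If $S$ is simply-laced, the two rulings of some Levi quadric specialize to the same class in $H_*(X_0,\mathbb Q)$. In particular, $H^*(X_0,\mathbb Q)\to H^*(X_t,\mathbb Q)$ is not surjective.*

*(b) If $S$ is the quadric $Q^{2m-1}$ with $m\ge2$, or if $S$ is a Lagrangian Grassmannian and $m=2$, then $X_0$ contains an $m$-dimensional subvariety $Z$ with $L^m\cdot Z=1$.*

Chern classes often separate the rulings. This gives a statement with no topological hypothesis.

**Theorem 3.** *Let $S$ be simply-laced with connected automorphism group. If the central fiber of a polarized degeneration of $S$ is a local complete intersection, then it is isomorphic to $S$.*

This applies to the Grassmannian of $p$-planes in $\mathbb C^{p+q}$ for $p\ne q$, to the spinor varieties of dimension at least $10$, and to both exceptional Hermitian symmetric spaces. It also applies to every $G/P$ of Picard number one of type $E_7$ or $E_8$. It fails for quadrics and Lagrangian Grassmannians.

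**Corollary.** *Let $S$ be as in Theorem 3. An elementary Mori contraction from a projective manifold onto a curve, with general fiber $S$, is a holomorphic fiber bundle.*

Polarized degenerations of projective spaces and quadrics are classical, through Fujita's theory of the $\Delta$-genus [F1]; see also [HN], and [F2] for del Pezzo fibrations. We do not remove the hypothesis of projectivity. The question of Kodaira–Spencer [KS] on smooth non-Kähler limits, answered for $\mathbb P^n$ by Siu [S] and for quadrics by Hwang [H], is not settled here. Nor do we decide whether Theorem 3 holds for Grassmannians with $p=q\ge3$.

The proofs in [HM1–3] deform free rational curves on $X_0$, which requires smoothness. We work instead with the metric that $(X,L)$ defines on $\mathcal O(1)$ over the field of Puiseux series. From [HM1] we keep the idea of induction through the variety of lines through a point. Recognizing a flag manifold by its $\mathbb P^1$-fibrations goes back to [OSWW, WW], and a reduction to homogeneous submanifolds in types $A$, $D$, $E$ appears in Li [L]; these works concern smooth varieties. For the background on norms and buildings see [GI, RTW]. The edge inequalities in (2.1) are familiar from Mirković–Vilonen polytopes [K].

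In §1 we introduce metrics and call those of trivial families standard. In §2 we show that a metric is standard if it is so on linear subspaces and quadrics. In §3 we study the limits of these subvarieties and prove Theorem 2. In §4 we deduce the other statements and give examples.

**Table of Contents**

§1 Metrics on homogeneous spaces over the Puiseux field

§2 Recognition of standard metrics

§3 Limits of linear subspaces and quadrics

§4 Cohomology and singularities of the central fiber

## §1 Metrics on homogeneous spaces over the Puiseux field

**(1.1)** Let $\mathbb K$ be the algebraically closed field of convergent Puiseux series in $t$, with valuation ring $\mathcal O$. We normalize the absolute value by $\log|t|=-1$, so that $\log|\mathbb K^*|=\mathbb Q$.

Let $G$ be a simply connected semisimple complex group, with Borel subgroup $B=TU$, set of simple roots $I$ and Weyl group $W$. Choose representatives $\dot w\in G(\mathbb C)$ for $w\in W$. For $J\subset I$, let $G_J$ be the semisimple subgroup with simple roots $J$, and write $G_\gamma=G_{\{\gamma\}}\cong SL_2$. Elements of these groups are $\mathbb K$-points unless otherwise stated.

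Let $\mathfrak a$ be the rational span of the coroots. For $\tau\in T$ define $\log|\tau|\in\mathfrak a$ by $\langle\lambda,\log|\tau|\rangle=\log|\lambda(\tau)|$. The Iwasawa decomposition $G(\mathbb K)=G(\mathcal O)T(\mathbb K)U(\mathbb K)$ defines a map
$$H_0:G(\mathbb K)\to\mathfrak a,\qquad H_0(k\tau u)=\log|\tau|\quad (k\in G(\mathcal O)).$$
Let $V_\lambda$ be the irreducible representation with highest weight vector $e_\lambda$. The maximum norm on $V_\lambda\otimes\mathbb K$ with respect to any complex basis satisfies $\log|ge_\lambda|=\langle\lambda,H_0(g)\rangle$.

**Lemma 1.** *(a) Given $g\in G$ and $J\subset I$, there are $k\in G_J$ and $a\in\mathfrak a$, with $a$ orthogonal to $J$, such that $H_0(gs)=H_0(ks)+a$ for all $s\in G_J$.*

*(b) Let $\lambda$ be dominant and nontrivial on every simple factor of $G$. Let $k,k'\in G$, and suppose that*
$$|\langle\lambda,H_0(kg)-H_0(k'g)\rangle-c|\le C\quad\text{for all }g\in G.$$
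*Then $|c|\le C$. If $C=0$, then $H_0(kg)=H_0(k'g)$ for all $g$.*

*Proof.* (a) Write $g=k_0\zeta ku$. Here $k_0\in G(\mathcal O)$, $k\in G_J$, the element $\zeta\in T$ centralizes $G_J$, and $u$ lies in the unipotent radical of the parabolic subgroup $G_JB$. Since $G_J$ normalizes this radical, we can take $a=\log|\zeta|$.

(b) We may assume $k'=1$. Choose a basis of $V_\lambda$ in the orbit $G(\mathbb C)e_\lambda$. The matrix entries of $k$ have absolute value at most $e^{C+c}$, and those of $k^{-1}$ at most $e^{C-c}$. Both matrices have determinant one, so $|c|\le C$. If $C=0$, the entries lie in $\mathcal O$. As the morphism $G\to SL(V_\lambda)$ is finite, $k\in G(\mathcal O)$. ∎

**(1.2)** A *metric of weight $\lambda$* is a function $f:G(\mathbb K)\to\mathbb Q$ such that
$$f(g\tau u)=f(g)+\langle\lambda,\log|\tau|\rangle\qquad(\tau\in T,\ u\in U),$$
and such that $f$ is right invariant under $G_\gamma$ whenever $\langle\lambda,\gamma^\vee\rangle=0$. For dominant $\lambda$ it is the logarithm of a homogeneous function on the cone $Ge_\lambda$. We call $f$ *standard* if
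$$f(g)=\langle\lambda,H_0(kg)\rangle+c\qquad\text{for some }k\in G,\ c\in\mathbb Q.$$
For $J\subset I$ put $f_{g,J}(s)=f(gs)$, which is a metric on $G_J$. We say that $f$ is *standard on $J$* if $f_{g,J}$ is standard for every $g\in G$. By Lemma 1(a), this property passes to subsets of $J$.

Now let $G$ be simple and $\alpha\in I$, with fundamental weight $\omega$. Let $f$ be a metric of weight $\omega$ which is standard on $\{\alpha\}$. Define the *derived metric* $f'$ by
$$f(gs)=\langle\omega,H_0(ks)\rangle+\tfrac12f'(g)\qquad(s\in G_\alpha),\tag{1}$$
where $k\in G_\alpha$ depends on $g$. By Lemma 1(b), $f'(g)$ is well defined. It is the logarithm of the determinant of the norm induced on the plane $gG_\alpha e_\omega\cup\{0\}$.

The function $f'$ is a metric of weight $\mu=2\omega-\alpha$. Indeed, by (1) it is right invariant under $G_\alpha$, under the unipotent radical of $G_\alpha B$, and under those $G_\gamma$ which commute with $G_\alpha$. An element $\zeta\in T$ centralizing $G_\alpha$ changes it by $\langle2\omega,\log|\zeta|\rangle=\langle\mu,\log|\zeta|\rangle$.

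Forming $f'$ commutes with restriction to any $J\ni\alpha$. By Lemma 1(a),
$$f(g)=\langle\omega,H_0(kg)\rangle+c\quad\Longrightarrow\quad f'(g)=\langle\mu,H_0(kg)\rangle+2c.\tag{2}$$
On $G_{I\setminus\{\alpha\}}$ the weight $\mu$ agrees with $-\alpha$. There it is dominant and nontrivial on every simple factor.

**(1.3)** Let $S=G/P$ be the space marked at $\alpha$. A connected subset $J\ni\alpha$ defines a homogeneous submanifold $S_J\subset S$, the orbit of the base point under $G_J$.

Suppose that $G$ is simply-laced. We call $J$ *linear* if it is a path starting at $\alpha$. Then $S_J$ is a linear subspace. We call $J$ *quadratic* if it consists of the path from $\alpha$ to a node $\delta$, possibly $\delta=\alpha$, together with two further neighbors $\gamma,\gamma'$ of $\delta$. If $|J|=m+1$, then $S_J$ is a quadric of dimension $2m$. These are the *Levi quadrics*. The rulings are represented by $S_{J\setminus\{\gamma'\}}$ and $S_{J\setminus\{\gamma\}}$. These are distinct Schubert varieties, so their classes in $H_{2m}(S,\mathbb Q)$ differ.

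In the other admissible cases $\alpha$ is a long root, and there is one Levi quadric. For $S=Q^{2m-1}$ it is $S$ itself. For a Lagrangian Grassmannian it is $S_{\{\alpha,\beta\}}\cong Q^3$, where $\beta$ is the neighbor of $\alpha$.

## §2 Recognition of standard metrics

**(2.1)** We first characterize the translates of $H_0$ by a condition in rank one.

**Proposition 1.** *Let $H:G(\mathbb K)\to\mathfrak a$ satisfy $H(g\tau u)=H(g)+\log|\tau|$. Suppose that the following holds for every $\gamma\in I$.*

$(P_\gamma)$ *For each $g\in G$ there are $k\in G_\gamma$ and $a\in\mathfrak a$, with $\langle\gamma,a\rangle=0$, such that $H(gs)=H_0(ks)+a$ for all $s\in G_\gamma$.*

*Then there is $k\in G$ with $H(g)=H_0(kg)$ for all $g$.*

*Proof.* Let $x_\gamma(y)$ denote the root subgroup of $\gamma$. In $(P_\gamma)$ we may take $k=\mathrm{diag}(v,v^{-1})x_\gamma(b)$, and then $\langle\gamma,H(g)\rangle=2\log|v|$. The first column of $kx_\gamma(y)\dot s_\gamma$ is $(v(y+b),v^{-1})$, up to a complex constant. Hence
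$$H(gx_\gamma(y)\dot s_\gamma)=s_\gamma H(g)+\max\big(0,\langle\gamma,H(g)\rangle+\log|y+b|\big)\,\gamma^\vee\tag{3}$$
for all $y\in\mathbb K$, where $b$ depends on $g$ and $\gamma$.

Let $w_0$ be the longest element of $W$. Call $g$ *orthonormal* if $H(g)=H(g\dot w_0)=0$. We claim that then $H(g\dot w)=0$ for all $w\in W$. Put $m_w=wH(g\dot w)$. By (3) with $y=0$,
$$m_{ws_\gamma}=m_w-c\,w\gamma^\vee\qquad\text{for some }c\ge0.$$
Along a reduced word for $w_0$ the coroots $w\gamma^\vee$ are positive. Since $m_1=m_{w_0}=0$, all the coefficients $c$ vanish. Every $w$ is an initial segment of such a word, which proves the claim. In particular, $g\dot w$ is again orthonormal.

Orthonormal elements exist. Multiplying by an element of $T$, we find $g_0$ with $H(g_0)=0$. Follow a reduced word $s_{\gamma_1}\cdots s_{\gamma_l}$ for $w_0$, taking $y=-b$ in (3) at each step. We obtain
$$H\big(g_0x_{\gamma_1}(y_1)\dot s_{\gamma_1}\cdots x_{\gamma_l}(y_l)\dot s_{\gamma_l}\big)=0.$$
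The argument lies in $g_0u\dot w_0T(\mathbb C)$ for some $u\in U$. So $g_0u$ is orthonormal.

Now let $g$ be orthonormal and $y\in\mathcal O$. Since $H(g\dot s_\gamma)=0$, we have $|b|\le1$ in (3). Therefore $H(gx_\gamma(y)\dot s_\gamma)=0$. The root $w_0s_\gamma\gamma$ is positive, so
$$gx_\gamma(y)\dot s_\gamma\dot w_0\in g\dot s_\gamma\dot w_0U,$$
and $H$ vanishes on this element too. Thus $gx_\gamma(y)\dot s_\gamma$ is orthonormal, and so is $gx_\gamma(y)$.

It follows that $H(gx)=0$ for all $x$ in the subgroup $\Gamma\subset G(\mathcal O)$ generated by $T(\mathbb C)$, the $\dot w$ and the $x_\gamma(\mathcal O)$. Every $\mathbb K$-point of $G/B$ extends to an $\mathcal O$-point, which lies in a $W$-translate of the big cell. Hence $G(\mathbb K)=\Gamma\,T(\mathbb K)U(\mathbb K)$, and $H(gx)=H_0(x)$ for all $x\in G$. ∎

**(2.2)** The next proposition is the inductive step. It holds in every type.

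**Proposition 2.** *Let $G$ be simple of rank at least two, and let $f$ be a metric of weight $\omega=\omega_\alpha$. Suppose that*

*(a) $f$ is standard on $\{\alpha,\beta\}$ for each neighbor $\beta$ of $\alpha$;*

*(b) $f'$ is standard on $I\setminus\{\alpha\}$.*

*Then $f$ is standard.*

*Proof.* Put $M=G_{I\setminus\{\alpha\}}$. By (b), for each $g$ there is $k_g\in M$ such that $f'(gs)-\langle\mu,H_0(k_gs)\rangle$ is independent of $s\in M$. By Lemma 1(b), the function $s\mapsto H_0(k_gs)$ does not depend on the choice of $k_g$. Define $H(g)\in\mathfrak a$ by
$$\langle\alpha,H(g)\rangle=2f(g)-f'(g),\qquad\langle\gamma,H(g)\rangle=\langle\gamma,H_0(k_g)\rangle\quad(\gamma\ne\alpha).$$

For $s\in M$ we may take $k_{gs}=k_gs$. We may leave $k_g$ unchanged when $g$ is multiplied on the right by an element of $T$ centralizing $M$, or by an element of the unipotent radical of $MB$. It follows that $H(g\tau u)=H(g)+\log|\tau|$. Since $f$ is $M$-invariant and $\mu=-\alpha$ on $M$, we also have
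$$H(gs)=H_0(k_gs)+a_g\qquad(s\in M),\tag{4}$$
with $a_g$ orthogonal to $I\setminus\{\alpha\}$. By Lemma 1(a), this gives $(P_\gamma)$ for $\gamma\ne\alpha$.

To verify $(P_\alpha)$, fix $g$, take $k\in G_\alpha$ as in (1), and put
$$D(s)=H(gs)-H_0(ks)\qquad(s\in G_\alpha).$$
By (1), $\langle\alpha,D(s)\rangle=0$. We must show that $\langle\gamma,D(s)\rangle$ is constant for every other simple root $\gamma$.

First let $\beta$ be a neighbor of $\alpha$, and put $J=\{\alpha,\beta\}$. By (a) and (2), there is $h\in G_J$ with
$$\langle\alpha,H(gs)\rangle=\langle\alpha,H_0(hs)\rangle\qquad(s\in G_J).\tag{5}$$
Fix $s\in G_J$ and let $s'$ vary in $G_\beta$. By $(P_\beta)$ and Lemma 1(a),
$$H(gss')=H_0(k_1s')+a_1,\qquad H_0(hss')=H_0(k_2s')+a_2,$$
with $k_i\in G_\beta$ and $\langle\beta,a_i\rangle=0$. Pair both with $-\alpha$, which is dominant and nontrivial on $G_\beta$. By (5) and Lemma 1(b) we get $H_0(k_1)=H_0(k_2)$. Hence
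$$\langle\beta,H(gs)\rangle=\langle\beta,H_0(hs)\rangle.$$
For $s\in G_\alpha$, Lemma 1(a) and (5) show that $H_0(hs)-H_0(ks)$ is constant. So $\langle\beta,D(s)\rangle$ is constant.

Next let $I'$ consist of the simple roots other than $\alpha$ and its neighbors. Then $G_{I'}$ commutes with $G_\alpha$. For $l\in G_{I'}$ and $s\in G_\alpha$ we have $f(gls)=f(gs)$, so the same $k$ serves in (1) for $gl$. Apply the preceding paragraph to $gl$. For each neighbor $\beta$ of $\alpha$ we obtain
$$\langle\beta,H(gsl)-H(gl)\rangle=\langle\beta,H_0(ks)-H_0(k)\rangle,\tag{6}$$
which is independent of $l$.

By (4) and Lemma 1(a), $H(gsl)=H_0(k'_sl)+a'_s$, with $k'_s\in G_{I'}$ and $a'_s$ orthogonal to $I'$. Let $\lambda$ be minus the sum of the neighbors of $\alpha$. As $I$ is connected, $\lambda$ is dominant and nontrivial on every simple factor of $G_{I'}$. By (6), the number $\langle\lambda,H_0(k'_sl)-H_0(k'_1l)\rangle$ is independent of $l$. Lemma 1(b) gives $H_0(k'_s)=H_0(k'_1)$. So $\langle\gamma,H(gs)\rangle$ is constant in $s$ for $\gamma\in I'$. Since $\langle\gamma,H_0(ks)\rangle=0$, this proves $(P_\alpha)$.

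By Proposition 1, $H$ is a left translate of $H_0$. The function $f-\langle\omega,H\rangle$ is right invariant under $B$. It is right invariant under $M$ by (4), and under $G_\alpha$ by (1) and the constancy of $D$. These subgroups generate $G$, so the function is constant. ∎

**(2.3)** In the simply-laced case the induction reduces everything to linear and quadratic subdiagrams.

**Proposition 3.** *Let $G$ be simple and simply-laced. A metric of weight $\omega_\alpha$ which is standard on all linear and quadratic subdiagrams is standard.*

*Proof.* For the induction we allow $G=G_1\times\dots\times G_r$, with one marked node $\alpha_i$ in each simple factor, and metrics of weight $\sum\omega_{\alpha_i}$. The linear and quadratic subdiagrams are then those of the factors, and each pair $\{\alpha_i,\alpha_j\}$ also counts as quadratic. We argue by induction on the rank. Rank one is trivial.

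Suppose $r\ge2$. By induction, $f$ is standard on each factor. For $s\in G_i$ put $d_s(g)=f(gs)-f(g)$, and let $j\ne i$. The elements $s$ for which $d_s$ is right $G_j$-invariant form a subgroup of $G_i$. This subgroup contains the marked parabolic subgroup, for whose elements $d_s$ is constant.

It also contains $G_{\alpha_i}$. Indeed, for $s\in G_{\alpha_i}$ the function $d_s$ is invariant under the marked parabolic subgroup of $G_j$. It is invariant under $G_{\alpha_j}$ because $f$ is standard on $\{\alpha_i,\alpha_j\}$. So the subgroup is all of $G_i$. Therefore
$$f(g_1\cdots g_r)=\sum_i f(g_i)+\text{const},$$
and $f$ is standard.

Suppose $r=1$. Condition (a) of Proposition 2 holds because $\{\alpha,\beta\}$ is linear. On $G_{I\setminus\{\alpha\}}$ the weight of $f'$ is the sum of the $\omega_\beta$ over the neighbors of $\alpha$, and there is one neighbor in each simple factor. If $J'$ is linear or quadratic for this marked diagram, then $J'\cup\{\alpha\}$ is linear or quadratic in $I$. By (2) and Lemma 1(a), $f'$ is standard on $J'$. The induction hypothesis, applied to each $f'_{g,I\setminus\{\alpha\}}$, gives condition (b). ∎

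**(2.4)** For Lagrangian Grassmannians we use two properties enjoyed by every metric that comes from a family. Call a metric $f$ of weight $\omega$ *finite* if $f-\langle\omega,H_0\rangle$ is bounded and $f$ is invariant under $\mathrm{Gal}(\mathbb K/F)$ for some field $F=\mathbb C(\{t^{1/d}\})$ of convergent Laurent series.

**Proposition 4.** *Let $G=Sp_{2r}$, let $\alpha$ be the long simple root, and let $\beta$ be its neighbor. A finite metric of weight $\omega_\alpha$ which is standard on $\{\alpha,\beta\}$ is standard.*

*Proof.* We verify condition (b) of Proposition 2. Here $M=SL_r$ and $\mu=2\omega_\beta$. Fix $g$, and enlarge $F$ so that $g\in G(F)$. The formula
$$\nu(se_{\omega_\beta})=\exp\big(\tfrac12f'(gs)\big)\qquad(s\in M)$$
defines a homogeneous function on $\mathbb K^r\setminus\{0\}$. Put $\nu(0)=0$. By (2), $f'$ is standard on $\{\beta\}$, so $\nu$ is an ultrametric norm on every plane. Hence it is an ultrametric norm on $\mathbb K^r$. It is Galois invariant, and by Lemma 1(b) it is comparable to the maximum norm. We must find an orthogonal basis.

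Vectors of $F^r$ whose norms lie in different cosets of $|F^*|$ are linearly independent over $F$. So the values of $\nu$ on $F^r\setminus\{0\}$ form a discrete subset of $\mathbb R_{>0}$. By comparability, the distance from a vector of $F^r$ to an $F$-subspace not containing it is positive, and it is therefore attained. The Gram–Schmidt process gives a basis $v_1,\dots,v_r$ of $F^r$ with
$$\nu\Big(\sum a_iv_i\Big)=\max_i|a_i|\,\nu(v_i)\tag{7}$$
for $a_i\in F$.

Let $z$ be a uniformizer of $F$. Any $v\in\mathbb K^r$ can be written as $\sum_{0\le j<N}z^{j/N}u_j$ with $u_j\in F^r$. Each summand is a complex linear combination of Galois conjugates of $v$. Hence $\nu(v)=\max_j\nu(z^{j/N}u_j)$, and (7) holds for $a_i\in\mathbb K$. Since $\nu$ takes values in $|\mathbb K|$, we may rescale the $v_i$ to norm one. Thus $f'_{g,I\setminus\{\alpha\}}$ is standard. ∎

## §3 Limits of linear subspaces and quadrics

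**(3.1)** Let $(X,L)$ be a polarized degeneration of $S=G/P$. We shrink $\Delta$ freely. In particular, we assume that $X_0\subset X$ is a homotopy equivalence, which defines the specialization maps. We also regard $X$ as a projective scheme over $\mathbb C\{t\}$.

The relative scheme of polarized isomorphisms from $S$ to the fibers is quasi-projective, with nonempty fibers over the punctured disk. So there is an isomorphism
$$\theta:(S,\mathcal O(1))_{\mathbb K}\to(X,L)_{\mathbb K},$$
defined over some $F=\mathbb C(\{t^{1/d}\})$.

A $\mathbb K$-point $x$ of $X$ extends uniquely to an $\mathcal O$-point. Pulling back $L^{-1}$ gives a lattice in the line $L_x^{-1}$, hence a norm $\|\cdot\|$ on it. The nonzero vectors of $\mathcal O(-1)$ over $S(\mathbb K)$ are the vectors $ge_\omega$. Thus
$$f(g)=\log\|\theta(ge_\omega)\|$$
is a metric of weight $\omega$. For the trivial family and $\theta=\mathrm{id}$ it is $\langle\omega,H_0\rangle$. Changing $\theta$ by an element of $G$ and a scalar produces all the standard metrics.

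**Lemma 2.** *The metric $f$ is finite. If it is standard, then after a base change $\Delta'\to\Delta$, $t=z^d$, the normalization $X'$ of $X\times_\Delta\Delta'$ is isomorphic to $S\times\Delta'$, and $L$ pulls back to $\mathcal O(1)$.*

*Proof.* Galois invariance is clear. For large $j$, the norm is computed by a basis of sections of $L^j$ over $X$. Over $F$ this basis differs from a complex basis of $H^0(S,\mathcal O(j))$ by an invertible matrix. This gives boundedness.

If $f$ is standard, adjust $\theta$ and $d$ so that $f=\langle\omega,H_0\rangle$. Since $X'$ is normal, a section $\sigma$ of $L^j$ on its generic fiber extends over $X'$ if and only if $|\sigma(v)|\le\|v\|^j$ for all $\mathbb K$-points $v$ of $L^{-1}$. Indeed, a pole along a component of $X'_0$ is detected on a germ of curve through a general point of that component. The same description holds on $S\times\Delta'$. The two section rings therefore coincide, and we take $\mathrm{Proj}$. ∎

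**(3.2)** We use Fujita's theorem [F1, Theorem (4.2)] in the following form. *If $A$ is an ample line bundle on an integral projective variety $Y$ of dimension $q$, then $h^0(Y,A)\le q+A^q$, and equality implies that $A$ is globally generated.*

**Proposition 5.** *Let $S_J$ be a linear subspace or a Levi quadric as in (1.3).*

*(a) If $S_J$ is linear, then $f$ is standard on $J$.*

*(b) If $S_J\cong Q^{2m}$, then $f$ is standard on $J$, or the two rulings specialize to the same class in $H_{2m}(X_0,\mathbb Q)$.*

*(c) If $S_J\cong Q^{2m-1}$, then $f$ is standard on $J$, or $X_0$ contains an $m$-dimensional subvariety of degree one.*

*Proof.* Fix $g\in G$ and put $q=\dim S_J$. After a base change, $\theta(gS_J)$ is a family of subvarieties over the punctured disk. Let $\mathcal Z\to\Delta'$ be the normalization of its closure. After a further base change and normalization we may assume that $\mathcal Z_0$ is reduced.

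The map $\mathcal Z\to X$ is finite, so $L$ pulls back to a relatively ample bundle $A$. The metric of $(\mathcal Z,A)$ is $f_{g,J}$. The direct image of $A$ is free, and its fiber at the origin is a subspace $V\subset H^0(\mathcal Z_0,A)$ of dimension $q+\deg S_J$.

We claim that $V$ has no base points. If $\mathcal Z_0$ is irreducible, this is Fujita's theorem. Otherwise $S_J$ is a quadric and $\mathcal Z_0=Y_1\cup Y_2$, with both components of degree one. They meet in codimension one, because a general curve section of $\mathcal Z_0$ is a limit of connected curves.

A nonzero section in $V$ vanishing on $Y_1$ is nonzero on $Y_2$ and vanishes along a divisorial component of $Y_1\cap Y_2$. Its divisor on the normalization of $Y_2$ has degree one, so this determines the divisor. Such sections are therefore proportional. It follows that the restriction of $V$ to $Y_1$ has dimension at least $q+1$. By Fujita's theorem it has no base points. The same holds on $Y_2$, which proves the claim.

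We obtain a finite bimeromorphic morphism from $\mathcal Z$ onto $\mathbb P^q\times\Delta'$, or onto a family of quadrics in $\mathbb P^{q+1}\times\Delta'$. In the second case the central quadric is not a double hyperplane, because $\mathcal Z_0$ is reduced and $V$ injects into $H^0(\mathcal Z_0,A)$. In both cases the target is normal, so the morphism is an isomorphism.

If $\mathcal Z_0$ is smooth, then $(\mathcal Z,A)$ is the trivial family with fiber $(S_J,\mathcal O(1))$. Since $G_J$ maps onto $\mathrm{Aut}^0(S_J)$, the metric $f_{g,J}$ is standard. This proves (a).

Suppose that $\mathcal Z_0$ is a singular quadric. It is a cone with vertex $\mathbb P^{\kappa-1}$, $\kappa\ge1$, over a smooth quadric of dimension $q-\kappa$.

If $q=2m$, the usual cell decomposition of this cone has exactly one cell of dimension $m$. So classes in $H_{2m}(\mathcal Z_0,\mathbb Q)$ are determined by their degrees. The two rulings become homologous in $\mathcal Z_0$, hence in $X_0$.

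If $q=2m-1$, the cone contains a linear $\mathbb P^m$. Its image in $X_0$ has degree one by the projection formula. ∎

**(3.3)** *Proof of Theorem 2.* Suppose that the conclusion of (a), respectively (b), fails. We show that $X_0\cong S$.

By Proposition 5, $f$ is standard on all the subdiagrams of (1.3). Hence $f$ is standard. This is immediate for an odd-dimensional quadric, and it follows from Propositions 3 and 4 in the other cases. By Lemma 2, $X'\cong S\times\Delta'$.

As $X$ is normal, it is the quotient of $X'$ by the cyclic group of order $d$. A generator acts on $X'_0=S$ by an automorphism $\varphi$ of finite order. The map $\rho:S\to X_0$ satisfies $\rho\circ\varphi=\rho$, and $\rho_*$ is the specialization map on homology. Moreover, $\varphi$ lifts to $\mathcal O(1)=\rho^*L$ and acts trivially on the fiber over each fixed point.

We claim that $\varphi=\mathrm{id}$. In our cases $\mathrm{Aut}(S)$ is the extension of the adjoint group by the diagram automorphisms fixing $\alpha$ [D]. Suppose that $\varphi$ induces a nontrivial diagram automorphism, so that $S$ is simply-laced. Let $\gamma$ be a moved node closest to $\alpha$, and let $\gamma'$ be its image. Both are adjacent to the same fixed node $\delta$, and they define a Levi quadric. The map $\varphi_*$ takes one of its rulings to the other. They then have the same image under $\rho_*$, contrary to assumption.

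So after conjugation $\varphi$ is given by some $\tau\in T(\mathbb C)$. Its lift to $\mathcal O(-1)$ is $c\tau$ for a constant $c$. At the $T$-fixed points we get $c\cdot(w\omega)(\tau)=1$ for all $w\in W$. Comparing $w$ with $ws_\alpha$ gives $(w\alpha)(\tau)=1$. If $G$ is simply-laced, all roots are trivial on $\tau$, and $\varphi=\mathrm{id}$.

In the remaining cases all long roots are trivial on $\tau$. If $\varphi\ne\mathrm{id}$, some short root is not. Conjugating by $W$, we may assume that it is a root of the Levi quadric $Q=S_J\cong Q^{2m-1}$. On the linear span of $Q$, the map $c\tau$ then fixes the $2m$ extremal weight vectors and does not fix the remaining weight vector. Since it preserves $Q$, it acts as a reflection. So $\rho|_Q$ factors through a finite map $Q/\langle\varphi\rangle=\mathbb P^{2m-1}\to X_0$, under which $L$ pulls back to $\mathcal O(1)$. The image of a linear $\mathbb P^m$ has degree one, contrary to assumption. This proves the claim.

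Thus $X'\to X$ has ramification index $d$ along $X'_0$. Since $t=z^d$, the fiber $X_0$ has multiplicity one. It is reduced because $X$ is normal. Then $X\times_\Delta\Delta'$ is normal, so it equals $X'$, and $X_0\cong S$. ∎

## §4 Cohomology and singularities of the central fiber

**(4.1)** *Proof of Theorem 1.* Put $n=\dim S$. The space $X$ is normal, because $X_0$ is reduced and the other fibers are smooth. Since $H^{2n}(X_0,\mathbb Z)\cong\mathbb Z$, the fiber $X_0$ is irreducible. As it is also reduced, the ring homomorphism
$$\mathrm{sp}:H^*(X_0,\mathbb Z)\to H^*(X_t,\mathbb Z)$$
is an isomorphism in degree $2n$. It therefore preserves the cup product pairings. By hypothesis these pairings are unimodular, on free groups of the same rank. So $\mathrm{sp}$ is an isomorphism.

Let $\eta\in H^2(X,\mathbb Z)$ restrict to $c_1(\mathcal O(1))$. A positive multiple of $\eta$ is the class of a $\pi$-ample line bundle. Hence $\eta$ maps to zero in the complex vector space $H^2(X,\mathcal O_X)$. Thus $\eta=c_1(L)$ for a $\pi$-ample line bundle $L$, and $(X,L)$ is a polarized degeneration.

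Alternative (a) of Theorem 2 is excluded because $\mathrm{sp}$ is surjective. In the cases of (b), the class $c_1(\mathcal O(1))^m$ is divisible by $2$ in $H^{2m}(S,\mathbb Z)$. On $Q^{2m-1}$ it is twice the class of a maximal linear subspace. On a Lagrangian Grassmannian, Pieri's rule gives $\sigma_1^2=2\sigma_2$. So every $m$-dimensional subvariety of $X_0$ has even degree, and (b) is excluded too. Hence $X_0\cong S$. ∎

**(4.2)** Let $S$ be simply-laced, and let $S_J\cong Q^{2m}$ be the Levi quadric given by $\delta,\gamma,\gamma'$. Put $R=S_{J\setminus\{\gamma'\}}$ and $R'=S_{J\setminus\{\gamma\}}$. Let $h_\gamma$ be the Coxeter number of the component of $I\setminus\{\delta\}$ containing $\gamma$, and define $h_{\gamma'}$ likewise.

**Lemma 3.** *We have $\mathrm{ch}_m(T_S)\cdot([R]-[R'])=h_\gamma-h_{\gamma'}$.*

*Proof.* Let $C$ be the variety of lines through the base point. It is the homogeneous space of $G_{I\setminus\{\alpha\}}$ marked at the neighbors of $\alpha$, and it is a product of Hermitian symmetric spaces. Let $\psi$ be the hyperplane class of its tangent embedding. Let $p$ and $\mathrm{ev}$ be the maps from the universal line to $C$ and to $S$. The Riemann–Roch formula of Araujo–Castravet [AC, Proposition 1.3] has the form
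$$\mathrm{ch}_{m-1}(T_C)=p_*\mathrm{ev}^*\mathrm{ch}_m(T_S)+\psi\cdot\xi$$
for some rational class $\xi$.

The lines in $S_J$ through the base point form a quadric of dimension $2m-2$. The lines in $R$ and in $R'$ give members $R_C$, $R'_C$ of its two rulings, and they sweep out $R$ and $R'$ birationally. Hyperplanes of $R_C$ and $R'_C$ are homologous, so $\psi\cdot\xi$ has the same value on both. Hence
$$\mathrm{ch}_m(T_S)\cdot([R]-[R'])=\mathrm{ch}_{m-1}(T_C)\cdot([R_C]-[R'_C]).$$
If $\delta\ne\alpha$, the smaller quadric is a Levi quadric in a factor of $C$, and we conclude by induction. If $\delta=\alpha$, then $m=2$, and the right side is the difference of the Fano indices of two factors of $C$. The index of a simply-laced Hermitian symmetric space is the Coxeter number of its group. ∎

**(4.3)** *Proof of Theorem 3.* Embed $X$ in $\mathbb P^N\times\Delta$. By flatness $X$ is a local complete intersection, so it has a normal bundle $\mathcal N$. The class
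$$\mathrm{ch}_m(T_{\mathbb P^N}|_X)-\mathrm{ch}_m(\mathcal N)\in H^{2m}(X,\mathbb Q)$$
restricts to $\mathrm{ch}_m(T_S)$ on $X_t$. By Theorem 2(a) and Lemma 3, it suffices to check that $h_\gamma\ne h_{\gamma'}$ for every Levi quadric. By hypothesis, no nontrivial diagram automorphism fixes $\alpha$.

In type $A$, the two numbers are $p$ and $q$, and $p\ne q$. In type $D_r$, we must have $r\ge5$ and $\alpha$ a spin node, and the numbers are $2$ and $r-2$.

In type $E$, suppose first that $\delta$ is the trivalent node. The two components are then arms of the diagram. They have equal length only for the two long arms of $E_6$. In that case $\alpha$ would lie outside both arms and would be fixed by the diagram involution, which is excluded.

Otherwise $\delta=\alpha$ is an inner node of an arm. One component is of type $A_i$ with $i\le3$, so its Coxeter number is at most $4$. The other has rank at least $4$, so its Coxeter number is at least $5$. ∎

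*Proof of the Corollary.* The Brauer group of the function field of the curve vanishes, so $\mathcal O(1)$ is defined on the generic fiber. It extends to a line bundle on the smooth total space. The extension is relatively ample because the relative Picard number is one. Every fiber is a divisor in a manifold, hence a local complete intersection. By Theorem 3 all fibers are isomorphic to $S$, and the family is locally trivial by the local rigidity of $S$ [Bo]. ∎

**(4.4) Remarks.**

1. Since $S$ is arithmetically Cohen–Macaulay, it degenerates flatly to the cone over a smooth hyperplane section. This cone is singular unless $S$ is a projective space. So the hypotheses on $X_0$ in Theorems 1 and 3 cannot be omitted.

2. For odd $n\ge3$, a quadric of rank $n$ in $\mathbb P^{n+1}$ is a reduced singular limit of $Q^n$. It has one cell in each dimension. So it has the same integral cohomology groups and the same rational cohomology ring as $Q^n$. Theorem 1 therefore needs the ring structure over $\mathbb Z$.

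3. Singular quadrics show that Theorem 3 fails for $Q^n$. For the Lagrangian Grassmannian, let the symplectic form on $\mathbb C^{2r}$ degenerate to a form with two-dimensional kernel. The isotropic $r$-planes form the zero scheme of a section of a vector bundle on the Grassmannian. The section is transverse along the planes meeting the kernel in a line. The remaining planes contain the kernel, and they form a singular locus of codimension three. The limit is thus a reduced singular local complete intersection.

4. Theorem 1 does not extend to all rational homogeneous spaces of Picard number one, because of the smooth degeneration of $B_3/P_2$ in [PP]. The other non-admissible spaces are not treated here.
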